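\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{A Stabilization Formula for Wall-Crossing Terms\\ and the Kotschick--Morgan Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{ q.e.d.\vskip 0.1in}

\begin{document}
\maketitle

\section{Introduction}
\subsection{Reducible Instantons in Lower Strata}
This paper proves the Kotschick--Morgan conjecture without describing
a neighborhood of any lower stratum of the moduli space of instantons.

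On a 4-manifold $X$ with $b^+=1$, the Donaldson invariants jump when
a path of metrics meets a reducible instanton $A$ (\cite{K}, \cite{KM}).
The jump is an integral over the link of a family
$[A]\times Sym^r(X)$ in the Uhlenbeck compactification, and this
link becomes very complicated as $r$ grows. Direct computations
reach $r=2$ (\cite{L}), and on algebraic surfaces one can use
Hilbert schemes instead (\cite{EG}, \cite{FQ}, \cite{GNY}).
The written treatments of the general case that we know of begin by
building a model of the link. Chen \cite{Ch} makes the bubble tree
compactification into a smooth orbifold and then applies equivariant
localization. Feehan and Leness \cite{FL} assemble a global space of
splicing data, and deduce the conjecture from a hypothesis on the
gluing maps. In both cases the main labor is to fit together the
gluing maps of all the strata. A proof announced by Morgan and
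Ozsv\'ath is mentioned in \cite{G}.

Our observation is that links on different manifolds can be compared
without being described. The argument has three steps.
\begin{enumerate}
\item A wall-crossing term makes sense for every $b^+\geq 1$, if the
path of metrics is replaced by a family with $b^+$ parameters (\S 3).
\item Each term of $X$ is a universal signed sum of terms of $X\# N$,
for $N=\CPbar$ and also for $N=S^2\times S^2$ (\S 4). The case
$N=\CPbar$, together with Hodge theory, shows that the terms do not
depend on the family (\S 5).
\item After enough such sums, Wall's theorems make the manifold
standard and supply many diffeomorphisms. Invariance under these
forces the conjectured formula (\S 6).
\end{enumerate}
Bubbles occur only in dimension counts. The only gluing is the
classical unobstructed gluing along one neck, as in the simplest
blow-up formula. We use no result of \cite{Ch}, \cite{FL} or
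\cite{KM}. In particular we neither need nor reprove the smooth
compactification of \cite{Ch}.

\subsection{Wall-Crossing Formula for 4-manifolds with $b^+=1$}
Let $X$ be smooth, closed, oriented and simply connected, with
$b^+=1$ and intersection form $q$. Let $P$ be an $SO(3)$-bundle and
$\alpha$ an integral lift of $w_2(P)$ with $p_1(P)\leq\alpha^2<0$. Put
$$
d=-p_1(P)-3\geq 0,\qquad r=(\alpha^2-p_1(P))/4 .
$$
Suppose that a generic path of metrics crosses the wall
$\alpha^\perp$, with $\alpha\cdot\omega$ increasing, where $\omega$ is
the period point. Let $D(\alpha)$ be the link of the resulting family
$[A]\times Sym^r(X)$. The wall-crossing term is
$$
\delta_P(\alpha)(z)=\langle\bar\mu(z),D(\alpha)\rangle,
\qquad z\in Sym^d(H_2(X)),
$$
where the moduli space is oriented by the lift $\alpha$. The change of
the Donaldson polynomial along the path is a signed sum of such terms.
We regard $\delta_P(\alpha)$, $q$ and $\alpha$ as polynomial functions
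on $H_2(X)$.
\vskip 0.1in
\noindent
{\bf Conjecture (Kotschick--Morgan): }{\it One has
\begin{equation}\label{km}
\delta_P(\alpha)=\sum_{i=0}^r a_i\,q^{r-i}\alpha^{d-2r+2i},
\end{equation}
with coefficients determined by $r$, $d$ and the homotopy type of $X$.}
\vskip 0.1in
\noindent
Terms with a negative exponent are omitted. (The exponent is printed
as $d-2r-2i$ in \cite{Ch}; homogeneity requires the one above.)
Theorem \ref{main} proves (\ref{km}) with $a_i$ depending only on
$r$, $d$ and $b^-(X)$, or equivalently on $r,d,\chi,\sigma$. The cases
$w_2(P)=0$ and $\alpha^2=-1$ need no separate treatment.

\subsection{Acknowledgements of Earlier Ideas}
The closest earlier arguments are those of G\"ottsche and Ruberman.
For $b^+=1$, the blow-up relation between wall-crossing terms appears
in \cite{G}, where it is used to compute the $a_i$ assuming the
conjecture. That paper also uses Qin's result that certain moduli
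spaces on $S^2\times S^2$ are empty at both ends of the K\"ahler cone.
Ruberman (\cite{R1}, \cite{R2}) turned Donaldson invariants of $X$ into
one-parameter invariants of $X\# N$ by gluing in a path of metrics that
crosses a wall on $N$; see \cite{BK} for Seiberg--Witten analogues.
Our \S 4 combines these two ideas. The use of a large diffeomorphism
group to restrict the shape of a polynomial invariant is familiar from
\cite{FM}. Cancelling an error by a dense cloud of small connected
summands, as we do in \S 5, is in the spirit of Taubes \cite{T}.

\section{Background}
We list the facts about instantons that we use, apart from the gluing
theorem, which is stated in \S 4.2. All 4-manifolds are smooth, closed,
oriented and simply connected. The number $b=b^+(X)$ is now arbitrary.

The {\it charge} of a connection on an $SO(3)$-bundle $P$ is
$n=-p_1(P)$. It is determined modulo 4 by $w_2(P)$. We normalize
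$\mathfrak{so}(3)$ so that unit vectors generate rotations of period
$2\pi$. An anti-self-dual (ASD) connection then has
$\|F\|^2_{L^2}=4\pi^2n$. Either it is irreducible, with trivial
stabilizer, or it preserves a splitting $\R\oplus L$. In the second case
we call it {\it reducible with respect to} $\gamma=c_1(L)$, a class defined
up to sign. The flat connection is the case $\gamma=0$.

A metric determines the subspace $H^+\subset H^2(X,\R)$ of self-dual
harmonic forms, and we write $\gamma^+$ for the projection of $\gamma$ to it.
An instanton reducible with respect to $\gamma$ exists exactly when
$\gamma^+=0$, and it is then unique. If $\gamma^+=0$, the harmonic
representative of $\gamma$ is ASD with squared norm $-\gamma^2$.
So for every closed 2-form $\eta$,
\begin{equation}\label{cs}
|\gamma\cdot[\eta]|\leq\sqrt{-\gamma^2}\,\|\eta^-\|_{L^2}.
\end{equation}

A {\it family} is a smooth map $g$ from a cube $B$ to the space of
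metrics. Fix $w_2$. Let $\M^*_n(g)$ be the space of pairs $(t,[A])$ with
$A$ an irreducible $g_t$-instanton of charge $n$. A point is
{\it regular} if the derivative of $F^+$ with respect to $(t,A)$ is onto.
Let $\Mbar_n(g)$ be the space of ideal instantons $(t,[A],\mathbf{x})$,
where the background $A$ is any $g_t$-instanton of charge $n-4l$ and
$\mathbf{x}\in Sym^l(X)$. Let $R_\gamma=R_{-\gamma}$ be the subset
where $A$ is reducible with respect to $\gamma$.

\vskip 0.05in\noindent
{\bf F1 (Compactness, \cite[\S 4.4]{DK}).} The space $\Mbar_n(g)$ is
compact and metrizable. Along a convergent sequence the backgrounds
converge smoothly, modulo gauge, away from the points of the limiting
$\mathbf{x}$. The sets $R_{\pm\gamma}$ are compact and disjoint, and
only finitely many are nonempty.

\vskip 0.05in\noindent
{\bf F2 (Generic metrics, \cite{FU}, \cite[\S 4.3]{DK}).} After a
small perturbation of $g$, supported in any given open subset of $X$,
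every $\M^*_n(g)$ is regular, of dimension $2n-3(1+b)+\dim B$.
We then call $g$ generic. A homotopy between generic families can be
made generic with its ends fixed. An irreducible instanton remains
irreducible on every open set.

\vskip 0.05in\noindent
{\bf F3 (Orientations, \cite[\S 3]{D}, \cite[\S 7.1]{DK}).}
Orientations of $B$ and $H^+$ and an integral lift $c$ of $w_2$ orient
these spaces. The determinant line of $d_A^*\oplus d_A^+$ is first oriented
at a split connection on $\R\oplus L_c$, using $H^+$ and the complex
structure of $L_c$. The orientation is carried to other charges by
adding standard instantons. Reversing $B$ or $H^+$ reverses it, and
replacing $c$ by $c'$ multiplies it by $(-1)^{(c-c')^2/4}$.

\vskip 0.05in\noindent
{\bf F4 (Divisors, \cite[\S\S 5.2, 9.2]{DK}).} Let $\Sigma$ be an
embedded oriented surface with a compact tubular neighborhood $\nu$.
Let $\mathcal{L}_\Sigma$ be the dual determinant line of the Dirac operator
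of $\Sigma$ coupled to the complexified 3-plane bundle. It is a gauge
equivariant line bundle over the connections on $\nu$. On irreducible
connections it represents $4\mu(\Sigma)$, where
$\mu(\Sigma)=-\frac14p_1(\mathbb{P})/[\Sigma]$ and $\mathbb{P}$ is the universal
bundle. At a split connection on $\R\oplus L$, the circle acts on its
fiber with weight $\pm2\langle c_1(L),\Sigma\rangle$.

Given $\Sigma_1,\ldots,\Sigma_d$ in general position, we choose the
$\nu_i$ so that no three meet. Let $V_i$ be the zero set of a section
$s_i$ of $\mathcal{L}_{\Sigma_i}$ over the irreducible connections on $\nu_i$.
For generic $g$ and generic sections, all intersections of the $V_i$ with
all $\M^*_n(g)$ are transverse.

\section{Wall-Crossing Terms for Families of Metrics}
Throughout \S\S 3--5 we assume $b\geq1$, orient $H^+$, and fix
$\alpha\in H^2(X,\Z)$ with $\alpha^2<0$ and an integer $r\geq0$. We put
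$$
w_2=\alpha\bmod 2,\qquad n=4r-\alpha^2,\qquad d=n-b-2,
$$
and assume $d\geq 0$. The cube $B$ has dimension $b$, so that
$\dim\M^*_n(g)=2d+1$.

\begin{definition}
A family $g$ is \emph{admissible for $\alpha$} if $\alpha^+\neq0$ over
$\partial B$. Its \emph{degree} $\deg(g,\alpha)$ is the degree of
$\alpha^+:(B,\partial B)\to(\R^b,\R^b\setminus0)$ in an oriented
trivialization of $H^+$ over $B$.
\end{definition}

\subsection{Definition of the Terms}
Take generic $g$ and generic sections. The space
$$
C=\M_n^*(g)\cap V_1\cap\cdots\cap V_d
$$
is an oriented 1-manifold over the interior of $B$.

\begin{lemma}\label{closure}
The closure of $C$ in $\Mbar_n(g)$ lies in $C\cup\bigcup_\gamma R_\gamma$.
\end{lemma}
\pf Let $(t,[A],\mathbf{x})$ be a limit point with $A$ irreducible of
charge $n-4l$. The points of $\mathbf{x}$ meet at most $2l$ of the $\nu_i$,
so $A$ lies on at least $d-2l$ of the $V_i$. The corresponding
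intersection has dimension at most
\begin{equation}\label{count}
(2d+1-8l)-2(d-2l)=1-4l.
\end{equation}
Hence $l=0$.\epf

Let $S$ be a finite set of nonzero lifts of $w_2$, distinct up to sign,
with $-n\leq\gamma^2<0$ and $g$ admissible for each $\gamma\in S$. A
{\it cutting function for $S$} is a continuous function $f$ on $\Mbar_n(g)$,
smooth on $\M_n^*(g)$, which is negative on $R_\gamma$ for $\gamma\in S$,
positive on the other $R_\gamma$, and positive over $\partial B$. By F1
such functions exist, with $\{f\leq0\}$ inside any given neighborhood of
$\bigcup_SR_\gamma$. After adding a small constant, $0$ is a regular value
of $f|_C$. By lemma \ref{closure} the set $C\cap f^{-1}(0)$ is then finite.
We orient it as the boundary of $C\cap\{f\leq0\}$.

\begin{definition}\label{defdelta}
With $f$ a cutting function for $\{\alpha\}$, and with the orientation
given by $c=\alpha$, put
$$
\delta_n(g,\alpha)(\Sigma_1\cdots\Sigma_d)=4^{-d}\,\#\big(C\cap f^{-1}(0)\big).
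$$
\end{definition}

\begin{prop}\label{basic}
1) $\delta_n(g,\alpha)$ is a symmetric multilinear form on $H_2(X)$,
independent of $f$ and of the sections.

2) It is unchanged by a homotopy of $g$ through admissible families.
We can therefore define it for any admissible $g$, by using a nearby
generic family.

3) If $f$ is a cutting function for $S$ and the orientation is given by $c$,
then
$$
4^{-d}\,\#\big(C\cap f^{-1}(0)\big)=
\sum_{\gamma\in S}(-1)^{(\gamma-c)^2/4}\,
\delta_n(g,\gamma)(\Sigma_1\cdots\Sigma_d).
$$
\end{prop}
\pf If $f,f'$ are cutting functions for $S$, then $C\cap\{ff'\leq0\}$ is
compact and misses $\partial B$. The two zero sets thus differ by the
boundary of a compact 1-chain, and the counts agree. Taking for $f'$ a product
of cutting functions $f_\gamma$ with disjoint sets $\{f_\gamma\leq0\}$, and
using F3, we get (3).

Omitting $V_1$ changes (\ref{count}) to $3-4l$, which is still negative for
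$l\geq1$. So $Z=\M^*_n(g)\cap V_2\cap\cdots\cap V_d\cap f^{-1}(0)$ is a
closed surface, and the number in definition \ref{defdelta} equals
$4^{1-d}\langle\mu(\Sigma_1),Z\rangle$. It is therefore linear in
$[\Sigma_1]$ and otherwise independent of $\Sigma_1,\nu_1,s_1$. The same
holds for each index. Symmetry is clear, as the $V_i$ have even
codimension. This gives (1).

For (2), take a generic homotopy, generic sections, and a cutting function
over $B\times[0,1]$. Now (\ref{count}) reads $2-4l$. So the zero set of $f$
in the cut-down space is a compact oriented cobordism between the two
finite sets.\epf

Suppose $b=1$, and let $g$ be a short generic path that crosses
$\alpha^\perp$ once, as in \S 1.2. Then $\deg(g,\alpha)=1$ and
\begin{equation}\label{same}
\delta_P(\alpha)=\delta_n(g,\alpha),\qquad n=-p_1(P).
\end{equation}
This is the usual evaluation of $\bar\mu$ by divisors. Indeed, the extension
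of $\mathcal{L}_{\Sigma_i}$ which defines $4\bar\mu(\Sigma_i)$ is trivialized by
$s_i$ wherever $\mathbf{x}$ misses $\nu_i$ and $s_i(A)\neq0$. By
(\ref{count}), these open sets cover all of the link except its points on
$C$. So the cup product is evaluated by counting those points.

\subsection{Changing the Metric in Small Balls}
Fix points $y_1,\ldots,y_k\in X$ and coordinates around them. Let $\hat X$ be
obtained by taking connected sums, possibly trivial ones, inside the balls of
radius $\rho$ about these points. Write $H^2(\hat X)=H^2(X)\oplus H'$.
A {\it $\rho$-modification} of $g$ is any family on $\hat X$ that equals $g$
outside the balls.

\begin{lemma}\label{balls}
Let $g$ be admissible for $\alpha$ and let $n'>0$. If $\rho$ is small, every
$\rho$-modification of $g$ is admissible for every class $\alpha+\beta$ with
$\beta\in H'$ and $-(\alpha+\beta)^2\leq n'$.
\end{lemma}
\pf For $t\in\partial B$ let $\eta$ be the harmonic form representing
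$\alpha^+$. Then $\alpha\cdot[\eta]=\|\eta\|^2$ has a positive lower bound.
Near $y_j$ write $\eta=d\xi_j$ with $|\xi_j|=O(|x-y_j|)$. Let $\chi_j$ be a
cut-off function equal to 1 on the $\rho$-ball and supported in the
$2\rho$-ball, with $|d\chi_j|=O(\rho^{-1})$. The closed form
$\eta'=\eta-\sum d(\chi_j\xi_j)$ is uniformly bounded, vanishes on the
$\rho$-balls, and is self-dual outside the $2\rho$-balls. It extends by zero to
$\hat X$, where
$$
(\alpha+\beta)\cdot[\eta']=\alpha\cdot[\eta],\qquad
\|(\eta')^-\|_{L^2}=O(\rho^2).
$$
For small $\rho$, (\ref{cs}) rules out $(\alpha+\beta)^+=0$.\epf

The $\rho$-modifications on a given $\hat X$ form a convex set. By
proposition \ref{basic}(2), they all have the same wall-crossing terms for
these classes $\alpha+\beta$.

\section{Gluing Theory and the Stabilization Formula}
\subsection{Two Model Manifolds}
We use two manifolds $N$, each with a class $\beta_N\in H^2(N,\Z)$ and a
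surface $e$ such that $\langle\beta_N,e\rangle=1$. We put $n_N=-\beta_N^2$ and
consider bundles with $w_2=\beta_N\bmod2$.
\begin{itemize}
\item $N=\CPbar$. Here $\beta_N$ is a generator, $n_N=1$, and $I$ is a point.
\item $N=S^2\times S^2$. Here $\beta_N$ has periods $(1,-1)$ on the two
factors, $e$ is the first factor, $n_N=2$, and $I=[1/T,T]$ with $T=n+2$.
\end{itemize}

\begin{lemma}\label{model}
There is a family $g^N$ over $I$, equal to a fixed flat metric near a point
$y_0\in N$, with the following properties.

1) Every instanton has charge at least $n_N$. Over $\partial I$ there is
none of charge at most $n+n_N$.

2) The whole family has exactly one instanton $A_N$ of charge $n_N$. It is
reducible with respect to $\beta_N$.

3) $A_N$ is regular, and the kernel of the derivative of $F^+$ with respect
to $(t,A)$ consists only of infinitesimal gauge transformations.
\end{lemma}
\pf {\it Case 1: $N=\CPbar$.} Charges are congruent to 1 modulo 4, which
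gives (1). At charge 1 there is one reducible instanton. The untwisted part
of its deformation complex has $H^1=H^2=0$, and the part twisted by $L$ has
$H^0=0$ and index zero. So (3) amounts to the surjectivity of $d_A^+$. For the
Fubini--Study metric this follows from the Weitzenb\"ock formula, since
$W^+=0$ and the scalar curvature is positive. Surjectivity of
$d_A^+:L^2_1\to L^2$ persists under a $C^0$-small change of metric, because
the curvature of $A$ changes little in $L^2$, and hence $A$ changes little
in $L^4$. So we may flatten the metric near $y_0$ and make it generic
elsewhere. There is then no irreducible instanton of charge 1, since the
dimension is $-1$.

{\it Case 2: $N=S^2\times S^2$.} Let $g^N_t$ be a product metric whose factors
have areas $1$ and $t$, each factor containing a fixed flat disk. Any connection on
the nontrivial $SO(3)$-bundle over $S^2$ satisfies $\int|F|\geq2\pi$. To see
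this, sweep out $S^2$ once by based loops. Their holonomies form a
noncontractible loop in $SO(3)$, whose length is at least $2\pi$ and at most
$\int|F|$.

In an orthonormal product frame an instanton has $F_{12}=-F_{34}$. Apply the
last inequality and Cauchy--Schwarz on each sphere $S^2\times\{y\}$ to get
$$
\int_N|F|^2\geq2\int_N|F_{12}|^2\geq 8\pi^2t .
$$
Using the other factor as well, the charge is at least $2\max(t,1/t)$. This
proves (1). If the charge is 2, then $t=1$ and the mixed components of $F$
vanish, so $F=\phi\,(vol_1-vol_2)$. The Bianchi identity gives $d_A\phi=0$.
Thus $A$ is reducible with respect to a class of square $-2$, which must be
$\pm\beta_N$. Conversely $\beta_N^+=0$ at $t=1$. This proves (2).

The metric is K\"ahler. So the twisted part of the deformation cohomology is
given by the sheaf cohomology of $\mathcal{O}(1,-1)$ and $\mathcal{O}(-1,1)$
(\cite[\S 6.4]{DK}). This vanishes by the K\"unneth formula. The untwisted
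part has $H^1=0$, and $H^2$ is spanned by the K\"ahler form $\omega_t$. Since
$\beta_N\cdot[\omega_t]=t-1$, the $t$-direction maps isomorphically onto
$H^2$. This proves (3).\epf

Define the finite set
$$
\Lambda_N(r)=\{\beta\in H^2(N,\Z)\mid
\beta\equiv\beta_N\ (\mathrm{mod}\ 2),\ 0<-\beta^2\leq n_N+4r\}.
$$
On $S^2\times S^2$ such a class has periods $(m,-m')$ with $m,m'$ odd and
$0<mm'\leq1+2r<T$. Then $\beta\cdot[\omega_t]=mt-m'$ has one zero, which is
interior to $I$. So $g^N$ is admissible for $\beta$, of degree
$\deg\beta=\mathrm{sign}(m)$. On $\CPbar$ we put $\deg\beta=1$.

\subsection{Gluing along One Neck}
Let $g$ be a family on $X$ equal to a fixed flat metric near a point $x_0$.
Identify annuli around $x_0$ and $y_0$ by inversion in the sphere of radius
$\sqrt\lambda$, composed with a reflection. This gives a family of conformal
structures on $X\#N$ over $B\times I$. We represent it by metrics $g^\lambda$
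equal to $g$ outside the $2\sqrt\lambda$-ball about $x_0$.

Cut off the self-dual harmonic forms of $X$ and $N$ near the neck, as in
lemma \ref{balls}. The resulting closed forms have the same classes, and their
ASD parts tend to zero in $L^2$. Therefore, uniformly over $B\times I$,
\begin{equation}\label{periods}
H^+(g^\lambda)\longrightarrow H^+(g)\oplus H^+(g^N)\qquad\mbox{as }\lambda\to0.
\end{equation}
We orient $H^+(g^\lambda)$ accordingly.

\begin{theorem}[{\cite[\S\S 7.2--7.3]{DK}}]\label{glue}
1) Let $\lambda_j\to0$ and let $A_j$ be instantons of a fixed charge $n'$ in the
families $g^{\lambda_j}$. Along a subsequence the parameters converge, and $A_j$
converges away from the neck and $l$ further points to instantons $A$ on $X$
and $A'$ on $N$. Their charges have sum at most $n'-4l$.

2) Let $U$ be a small closed ball around a regular point $u\in\M_n^*(g)$
over the interior of $B$. For small $\lambda$ there is an embedding
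$$
G_\lambda:U\times S^2\to\M^*_{n+n_N}(g^\lambda)
$$
onto a codimension zero set of regular points. Here $S^2=SO(3)/SO(2)$
parametrizes the identifications of the fibers at the neck, modulo the
stabilizer of $A_N$. As $\lambda\to0$, $G_\lambda(u',\cdot)$ converges to
$(u',A_N)$, smoothly away from the neck and uniformly on $U\times S^2$.

3) If $n'=n+n_N$ and the limit in (1) is $(u,A_N)$, then $A_j$ lies in
$G_{\lambda_j}(\mathrm{int}\,U\times S^2)$ for large $j$.
\end{theorem}
By lemma \ref{model}(3), this is the unobstructed case of the connected sum
theorem. It is written in \cite{DK} for a single metric, and used with a
parameter in \cite[\S 3]{R1}. Parameters are treated as additional unknowns.
They add to $d_A^+$ a term of finite rank, which is supported away from the neck
because the metrics are constant there. Regularity gives right inverses on $X$
and $N$ for the enlarged operators. The extra terms do not meet the cut-off
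functions, so the patching of the right inverses and all estimates on the
neck are unchanged.

\begin{lemma}\label{sign}
Orient the moduli spaces by $\alpha$ and $\alpha+\beta_N$. The sphere $S^2$ can
be oriented so that $\langle\mu(e),G_\lambda(u\times S^2)\rangle=1$. Then
$G_\lambda$ multiplies orientations by a sign $\epsilon(b,N)$ that depends
only on $b$ and $N$.
\end{lemma}
\pf Over $S^2\times e$ the universal bundle is
$SO(3)\times_{SO(2)}(\R\oplus L)=\R\oplus(\Theta\otimes L)$, where $\Theta\to S^2$ has
degree $\pm2$ and $c_1(L)=\beta_N$. Hence
$\langle\mu(e),S^2\rangle=-\frac14\cdot2\cdot(\pm2)\langle\beta_N,e\rangle=\mp1$.

On determinant lines $G_\lambda$ induces the excision isomorphism between the
line on $X\#N$ and the product of the lines on $X$ and $N$ with
$\det\mathfrak{so}(3)$ (\cite[\S 3]{D}). This isomorphism is defined for all
connections, and it commutes with adding instantons away from the neck. By F3
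we may therefore compute its sign at split connections on $\R\oplus L_\alpha$
and $\R\oplus L_{\beta_N}$, glued so that the splittings match. On the twisted
parts the isomorphism is complex linear, so it preserves orientations. On the
untwisted parts it involves only $H^0$ and the decomposition (\ref{periods}).
Any remaining sign comes from reordering factors whose dimensions modulo 2
are determined by $b$ and $N$.\epf

\subsection{The Stabilization Formula}
\begin{prop}\label{stab}
Let $g$ be admissible for $\alpha$ and equal to a fixed flat metric near
$x_0$. For small $\lambda$ and all $\beta\in\Lambda_N(r)$, the family
$g^\lambda$ is admissible for $\alpha+\beta$, of degree
$\deg(g,\alpha)\deg\beta$. For $z\in Sym^d(H_2(X))$,
$$
\delta_n(g,\alpha)(z)=\epsilon(b,N)\sum_{\beta\in\Lambda_N(r)}
(-1)^{(\beta-\beta_N)^2/4}\;\delta_{n+n_N}(g^\lambda,\alpha+\beta)(z\,e).
$$
\end{prop}
\pf By (\ref{periods}), $(\alpha+\beta)^+$ converges uniformly to
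$(\alpha^+,\beta^+)$. This gives the first assertion. It also shows, by
proposition \ref{basic}(2), that for small $\lambda$ neither side of the formula
changes if we decrease $\lambda$ or perturb $g$ slightly away from $x_0$. So let
$g$ be generic. Let $z=\Sigma_1\cdots\Sigma_d$, with all $\nu_i$ away from
$x_0$ and with generic sections $s_i$. We take $e$ away from $y_0$.

{\it Step 1, one cutting function for both manifolds.} Fix a closed ball
$X_0\subset X\setminus\{x_0\}$ and a reference metric on it. Put
$$
\psi(A)=\frac{\langle F_A\otimes F_A\rangle}{1+|F_A|^2}\Big|_{X_0}
\ \in\ \mathcal{H}=L^2(X_0,\Lambda^2\otimes\Lambda^2),
$$
where the brackets contract the Lie algebra factors. This is smooth in $A$ and
gauge invariant. It is pointwise bounded, so by dominated convergence it is
continuous under convergence away from finitely many points.

For a reducible instanton, $\psi$ determines the harmonic form of its class
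up to sign at each point of $X_0$. If two reducibles for the same metric have
the same $\psi$, their harmonic forms thus agree, up to a fixed sign, on an open
set. By unique continuation their classes agree up to sign. So
$(t,\psi)$ maps the sets $R_{\pm\gamma}$ to disjoint compact subsets of
$B\times\mathcal{H}$. Choose a smooth function $\Phi$ on $B\times\mathcal{H}$
that is negative on the image of $R_\alpha$, and positive on the other images and
on $\partial B\times\mathcal{H}$. Then $f=\Phi(t,\psi(A))$ is a cutting function
for $\{\alpha\}$. We may assume that $0$ is a regular value of $f|_C$.

The same expression defines $f$ on $\Mbar_{n+n_N}(g^\lambda)$. We claim that
for small $\lambda$ it is a cutting function for $S=\alpha+\Lambda_N(r)$. It
is positive over $\partial B\times I$. Over $B\times\partial I$ the moduli space
is empty, by theorem \ref{glue}(1) and lemma \ref{model}(1). By (\ref{periods}),
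the classes of reducibles stay in a finite set as $\lambda\to0$. Suppose that one of
them, $\gamma+\beta$, occurs along a sequence $\lambda_j\to0$. The limits on
$X$ and $N$ are then reducible with respect to $\gamma$ and $\beta$. So $f$ is
eventually negative there if $\gamma=\pm\alpha$, and positive otherwise.
Moreover $\beta^2<0$, and if $\gamma=\alpha$ the bound on the charge gives
$\beta\in\Lambda_N(r)$. This proves the claim.

{\it Step 2, locating the zeros.} Let $Z_\lambda\subset\Mbar_{n+n_N}(g^\lambda)$
be the compact set where $f=0$ and, for each $i\leq d$, either $s_i(A)=0$ or
$\mathbf{x}$ meets $\nu_i$. Take points of $Z_{\lambda_j}$ with
$\lambda_j\to0$, and apply theorem \ref{glue}(1) to their backgrounds.

The limit on $N$ has charge at least $n_N$. So the limit $A$ on $X$ has charge
$n-4l$ with $l\geq0$, and there are at most $l$ bubble points, including the
limits of the points of $\mathbf{x}$. Since $f(t,A)=0$, the connection $A$ is
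irreducible and $t\notin\partial B$. It lies on at least $d-2l$ of the $V_i$,
so (\ref{count}) forces $l=0$. Thus no charge is lost, $\mathbf{x}$ is
eventually empty, and the limit on $N$ is $A_N$. The limit on $X$ is one of the
finitely many points $u\in C\cap f^{-1}(0)$.

Choose disjoint small balls $U$ around these points. By theorem \ref{glue}(3),
for small $\lambda$ the set $Z_\lambda$ lies in the union of the sets
$G_\lambda(\mathrm{int}\,U\times S^2)$.

{\it Step 3, counting the zeros.} Trivialize each $\mathcal{L}_{\Sigma_i}$ near
$u|_{\nu_i}$. The map $(f,s_1,\ldots,s_d):U\to\R\times\C^d$ has $u$ as its only zero,
and this zero is nondegenerate. The corresponding map on $U\times S^2$
converges to it uniformly. Add a section $s_e$ of $\mathcal{L}_e$, a bundle of
degree 4 on $S^2$ by lemma \ref{sign}. The relative Euler number of
$(f,s_1,\ldots,s_d,s_e)$ on $G_\lambda(U\times S^2)$ is then
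$4\epsilon(b,N)$ times the sign of $u$.

Now fix $\lambda$, and perturb $g^\lambda$, $f$ and the sections slightly to make
them generic. The regular pieces $G_\lambda(U\times S^2)$ persist by the implicit
function theorem, with the same Euler numbers. By F1 and step 2 no zero appears
outside them. So the total count on $X\#N$, divided by $4^{d+1}$, is
$\epsilon(b,N)\,\delta_n(g,\alpha)(z)$. Proposition \ref{basic}(3), with
$c=\alpha+\beta_N$, identifies it with the stated sum.\epf

\section{Blow-ups and Independence of the Family}
Two families of degree one are joined by a linear homotopy, but this homotopy
need not be admissible. We repair it on a blow-up of $X$, where the areas of the
exceptional curves can be used to move the periods.

\begin{prop}\label{indep}
If $g^0$ and $g^1$ are admissible for $\alpha$ and have degree one, then
$\delta_n(g^0,\alpha)=\delta_n(g^1,\alpha)$.
\end{prop}
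\pf By lemma \ref{balls} with $\hat X=X$, we may assume that both families
equal the Euclidean metric on a small coordinate ball $O$. So does the linear
homotopy between them. It is parametrized by $(t,\tau)\in Q=B\times[0,1]$.

{\it Step 1, the required correction.} Choose an oriented orthonormal basis
$\eta_1,\ldots,\eta_b$ of self-dual harmonic forms, smoothly over $Q$. Put
$p=(\alpha\cdot[\eta_i])_i:Q\to\R^b$. Both ends have degree one. So by Hopf's
theorem there is a smooth $p':Q\to\R^b$ that equals $p$ near $\tau=0,1$ and has
no zero on $\partial B\times[0,1]$.

A nonzero harmonic form does not vanish identically on $O$. By compactness of
$Q\times S^{b-1}$, there are distinct points $x_1,\ldots,x_J\in O$ and
constant self-dual forms $\omega_j$ of length $\sqrt2$ such that, at every point
of $Q$, the vectors
$$
v_j=\big(\langle\eta_i(x_j),\omega_j\rangle\big)_i\in\R^b
$$
lie in no closed half-space through the origin. Every vector of $\R^b$ is then a
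strictly positive combination of the $v_j$, and locally on $Q$ the coefficients
can be chosen smoothly. A partition of unity and a cut-off in $\tau$ give smooth
functions $c_j\geq0$ on $Q$ with
\begin{equation}\label{corr}
p+\sum_jc_jv_j=p',\qquad c_j=0\ \mbox{ at }\tau=0,1.
\end{equation}

{\it Step 2, the local model.} Each $\omega_j$ is the K\"ahler form of an
identification $\R^4=\C^2$. Fix a K\"ahler metric on the blow-up of $\C^2$ at
the origin that is Euclidean outside the unit ball. Rescaling gives a smooth
family of K\"ahler metrics, in which the exceptional curve $E$ has any area $a>0$
and the metric is Euclidean outside a ball of radius $O(\sqrt a)$.

A constant self-dual form $\theta$ is a combination of $\omega_j$ and the real
and imaginary parts of $dz_1\wedge dz_2$. Replace $\omega_j$ by the new K\"ahler
form and pull back $dz_1\wedge dz_2$. We get a closed self-dual form $\hat\theta$,
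equal to $\theta$ outside the ball, with
\begin{equation}\label{area}
\int_E\hat\theta=\tfrac12\,a\,\langle\theta,\omega_j\rangle .
\end{equation}

{\it Step 3, an admissible homotopy.} Let $\ell$ be a large integer. Around each
$x_j$ take a cubical grid of $\ell^4$ points with mesh $C_0\ell^{-2}$. Blow up
these points using the complex structure of $\omega_j$. This gives
$\hat X=X\#k\CPbar$ with $k=J\ell^4$. Consider a class
\begin{equation}\label{beta}
\beta=\sum_Em_E\,PD(E),\qquad m_E\mbox{ odd},\qquad-(\alpha+\beta)^2\leq n+k,
\end{equation}
and suppose for now that all $m_E>0$. For $0<\kappa\leq1$, insert the model of
step 2 at each grid point near $x_j$, with
$$
\mathrm{area}(E)=\frac{2(c_j+\kappa)}{m_E\,\ell^4}.
$$
The modified balls are disjoint if $C_0$ is large in terms of $\max c_j$. They lie
within a distance $\varepsilon=O(\ell^{-1})$ of the $x_j$. We obtain a family of
metrics on $\hat X$ over $Q$.

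Near $x_j$ write $\eta_i-\eta_i(x_j)=d\xi$ with $|\xi|=O(|x-x_j|^2)$. Subtract
$d(\chi\xi)$, with $\chi$ a cut-off function at scale $\varepsilon$, to make $\eta_i$
constant on the $\varepsilon$-ball. This changes $\eta_i$ by $O(\varepsilon)$ on a
set of volume $O(\varepsilon^4)$. Then extend over the exceptional curves by step 2.
We obtain closed forms $\hat\eta_i$ on $\hat X$. By (\ref{corr}) and (\ref{area}),
$$
\|\hat\eta_i^-\|_{L^2}=O(\ell^{-3}),\qquad
\big((\alpha+\beta)\cdot[\hat\eta_i]\big)_i=p'+\kappa\sum_jv_j .
$$
At a point of $Q$ where $(\alpha+\beta)^+=0$, inequality (\ref{cs}) therefore gives
$$
\Big|p'+\kappa\sum_jv_j\Big|\leq\sqrt{n+J\ell^4}\cdot O(\ell^{-3})=O(\ell^{-1}),
$$
with constants independent of $\beta$ and $\kappa$. But $|p'|$ has a positive lower
bound on $\partial B\times[0,1]$. We can thus fix $\ell$ so that, for each such
$\beta$ and all small $\kappa$, the homotopy is admissible for $\alpha+\beta$.

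{\it Step 4, conclusion.} Take $\rho$ as in lemma \ref{balls}, for the families
$g^0,g^1$, the $k$ grid points and $n'=n+k$. For $\tau=0,1$ and $\beta$ as in
(\ref{beta}), let $D_\tau(\beta)$ be the common value of
$\delta_{n+k}(\hat g,\alpha+\beta)$ on the $\rho$-modifications $\hat g$ of $g^\tau$.

Since $c_j=0$ at $\tau=0,1$, the ends of the homotopy of step 3 are
$\rho$-modifications when $\kappa$ is small. So $D_0(\beta)=D_1(\beta)$ if all
$m_E>0$. The reflection $E\mapsto-E$ is induced by a diffeomorphism supported near
$E$, and this diffeomorphism preserves the set of $\rho$-modifications. Hence
$D_0(\beta)=D_1(\beta)$ for all signs of the $m_E$.

Finally, apply proposition \ref{stab} with $N=\CPbar$ at the $k$ points in turn,
with necks inside the $\rho$-balls. It expresses $\delta_n(g^\tau,\alpha)(z)$ as a
signed sum of the numbers $D_\tau(\beta)(z\,e_1\cdots e_k)$. The classes $\beta$
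and the signs are the same for $\tau=0$ and $\tau=1$.\epf

Call $\alpha$ {\it crossable} if it has an admissible family $g$ of degree $\pm1$.
In that case put
$$
\delta_n(X,\alpha)=\deg(g,\alpha)\,\delta_n(g,\alpha).
$$
Reversing $B$ or $H^+$ changes the sign of both factors. So by proposition
\ref{indep} this form depends on no choices. In particular it is natural under
orientation preserving diffeomorphisms. By lemma \ref{balls} we can always take
$g$ flat near a point, and proposition \ref{stab} becomes
\begin{corollary}\label{cor}
If $\alpha$ is crossable, so is $\alpha+\beta$ for each $\beta\in\Lambda_N(r)$, and
$$
\delta_n(X,\alpha)(z)=\sum_{\beta\in\Lambda_N(r)}
\pm\,\delta_{n+n_N}(X\#N,\alpha+\beta)(z\,e).
$$
The signs depend only on $b$, $N$ and $\beta$.
\end{corollary}

\section{Kotschick--Morgan Conjecture}
\subsection{Review of Wall's Theorems}
\begin{theorem}[Wall]\label{wall}
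1) \cite{W3} If $Z$ and $Z'$ have isomorphic intersection forms, then
$Z\#k(S^2\times S^2)$ and $Z'\#k(S^2\times S^2)$ are diffeomorphic, preserving
orientation, for all large $k$.

2) \cite{W2} If $Z$ is indefinite, every automorphism of the intersection form of
$Z\#(S^2\times S^2)$ is induced by a diffeomorphism.

3) \cite{W1} In a unimodular lattice with $b^+,b^-\geq2$, the automorphisms act
transitively on the primitive non-characteristic vectors of any given square.
\end{theorem}
We also use Borel's density theorem \cite{B} in the following form. If $K$ is a
nondegenerate lattice with $b^+,b^-\geq2$, then every subgroup of finite index in
$SO(K)$ is Zariski dense in $SO(K\otimes\C)$.

\begin{lemma}\label{poly}
Let $Y=Z\#(S^2\times S^2)$ with $b^+(Z)\geq1$ and $b^-(Z)\geq2$. Fix a charge $n'$ and
an integer $m<0$. There is a polynomial $\Pi_m$ in two variables such that
$$
\delta_{n'}(Y,\gamma)=\Pi_m(q_Y,\gamma)
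$$
for all primitive non-characteristic $\gamma$ of square $m$ for which the left
side is defined.
\end{lemma}
\pf Take one such $\gamma$ and let $K=\gamma^\perp\subset H_2(Y,\Z)$. The lattice
$K\oplus\Z\,PD(\gamma)$ has finite index in $H_2(Y,\Z)$. So a subgroup of finite
index in $SO(K)$ extends to automorphisms of $H_2(Y,\Z)$ fixing $\gamma$. By theorem
\ref{wall}(2) and naturality, this subgroup preserves $\delta_{n'}(Y,\gamma)$. By
density so does $SO(K\otimes\C)$, whose invariants on $K\otimes\C$ are the
polynomials in $q_Y|_K$. Hence $\delta_{n'}(Y,\gamma)$ is a polynomial in $\gamma$ and
$q_Y-\gamma\otimes\gamma/m$. By theorem \ref{wall}(2) and (3), every other such class is the
image of $\gamma$ under a diffeomorphism. So the same polynomial serves for all of
them.\epf

\subsection{Reducible Instantons and the Powers of $q$}
From now on $b^+(X)=1$, and we are in the situation of \S 1.2. By (\ref{same}),
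$\alpha$ is crossable and $\delta_P(\alpha)=\delta_n(X,\alpha)$.

\begin{lemma}\label{vanish}
$\delta_P(\alpha)(\Sigma_1\cdots\Sigma_d)=0$ if $\langle\alpha,\Sigma_i\rangle=0$
for at least $2r+1$ indices $i$.
\end{lemma}
\pf Use a path that crosses the wall once, so that $R_\alpha=[A]\times Sym^r(X)$.
By unique continuation $A|_{\nu_i}$ is not flat, so its stabilizer is a circle. For
each of the given indices this circle acts trivially on the fiber of
$\mathcal{L}_{\Sigma_i}$, by F4. By the slice theorem we can then choose $s_i$ with no
zero near $A|_{\nu_i}$.

Any $r$ points of $X$ miss one of these $2r+1$ neighborhoods $\nu_i$. A sequence
converging to a point of $R_\alpha$ converges smoothly to $A$ on that $\nu_i$, and so
it eventually leaves $V_i$. Thus the closure of $C$ misses $R_\alpha$, and some
cutting function has no zero on $C$.\epf

\subsection{The Proof of the Conjecture}
\begin{theorem}\label{main}
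The Kotschick--Morgan conjecture holds. The coefficients $a_i$ in (\ref{km})
depend only on $r$, $d$ and $b^-(X)$.
\end{theorem}
\pf Note that $n=d+3$ and $\alpha^2=4r-n$ are determined by $r$ and $d$. Take
$k>r$ and put
$$
Y=X\#N_0\#N_1\#\cdots\#N_k,\qquad N_0=\CPbar,\quad N_1=\cdots=N_k=S^2\times S^2.
$$
Apply corollary \ref{cor} $k+1$ times. With $n'=n+1+2k$ and $h\in H_2(X)$, we get
\begin{equation}\label{sum}
\delta_P(\alpha)(h^d)=\sum_\beta\pm\,\delta_{n'}(Y,\alpha+\beta)(h^d\,e_0\cdots e_k).
\end{equation}
The sum is over the classes $\beta=\beta_0+\cdots+\beta_k$ with
$$
\beta_i\in\Lambda_{N_i}(r),\qquad\sum_{i=0}^k(-\beta_i^2-n_{N_i})\leq4r .
$$
This index set and the signs depend only on $r$ and $k$.

Each number $-\beta_i^2-n_{N_i}$ is a nonnegative multiple of 4. Since $k>r$, one of
them with $i\geq1$ is zero, so that $\beta_i=\pm\beta_{N_i}$. Then
$\langle\alpha+\beta,e_i\rangle=\pm1$ while $e_i\cdot e_i=0$. Thus {\it every class
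$\alpha+\beta$ in (\ref{sum}) is primitive and non-characteristic}, whatever $\alpha$
is, and lemma \ref{poly} applies to every term.

Write $e(t)=t_0e_0+\cdots+t_ke_k$. By polarization, $\delta_P(\alpha)(h^d)$ is the
coefficient of $t_0\cdots t_k$ in
\begin{equation}\label{final}
\frac{d!}{(d+k+1)!}\sum_\beta\pm\,\Pi_{\alpha^2+\beta^2}
\Big(q(h)+e(t)\cdot e(t),\ \langle\alpha,h\rangle+\langle\beta,e(t)\rangle\Big).
\end{equation}
So $\delta_P(\alpha)$ is a polynomial in $q$ and $\alpha$. This polynomial is unique,
because $b_2(X)\geq2$ and so $q$ and $\alpha$ are algebraically independent.

Let $(X',\alpha')$ be another pair with the same $r$, $d$ and $b^-$. The forms of
$X\#\CPbar$ and $X'\#\CPbar$ are odd and indefinite, of the same rank and signature,
and hence isomorphic. By theorem \ref{wall}(1) we can take $k>r$ so large that
$Y\cong Y'$. The same polynomials $\Pi_m$ then serve for $Y$ and $Y'$, and
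(\ref{final}) gives the same polynomial for both pairs. Therefore
$$
\delta_P(\alpha)=\sum_{0\leq 2j\leq d}b_j\,q^j\alpha^{d-2j},
$$
with $b_j$ depending only on $r$, $d$ and $b^-(X)$.

Finally put $h=PD(\alpha)+sh'$, where $\langle\alpha,h'\rangle=0$ and $q(h')>0$. If $j$
is the largest index with $b_j\neq0$, then $\delta_P(\alpha)(h^d)$ has degree exactly
$2j$ in $s$. By lemma \ref{vanish} this degree is at most $2r$. So $b_j=0$ for $j>r$,
and (\ref{km}) holds with $a_i=b_{r-i}$.\epf

\end{document}
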